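\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\db}{\overline\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\DeclareMathOperator{\Obs}{Obs}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
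\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Nonabelian cohomology and obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Obstructions to deforming a compact K\"ahler manifold are known to pair to
zero with its Dolbeault cohomology. We prove that they also pair to zero with
its nonabelian Dolbeault cohomology, and we do the same for pairs. The
resulting bound on the obstruction space is strictly stronger. It implies
that a compact K\"ahler manifold smoothly fibered by Calabi--Yau manifolds
over an irreducible locally symmetric variety of rank at least two is
unobstructed.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact K\"ahler manifold, and let $\Obs(M)\subseteq H^2(T_M)$
be the span of all obstructions to its deformations. The main theorem of
Clemens' paper \cite[Theorem 10.1]{Cl}, often called the Kodaira principle,
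places $\Obs(M)$ inside
\[
\Ann_{ab}(M):=\ker\Big(H^2(T_M)\to
\bigoplus\nolimits_{p,q}\Hom\big(H^{p,q}(M),H^{p-1,q+2}(M)\big)\Big).
\]
The principle has other proofs (\cite{Ra}, \cite{M1}, \cite{FM}). The
K\"ahler condition can be relaxed to full or partial degeneration of the
Fr\"olicher spectral sequence (\cite[Corollary 8.8.4]{M2}, \cite{WX}). There
are parallel semiregularity theorems for subvarieties and sheaves (\cite{Bl},
\cite{BF}, \cite{IM}, \cite{Pr}, \cite{BLM}). In all these results the
obstruction is tested against ordinary cohomology, and as far as we know
$\Ann_{ab}(M)$ has remained the best general bound for a K\"ahler manifold.
Our purpose is to lower it. The guiding idea is this:

\begin{quote}
A $\db$-closed form is a solution of the Maurer--Cartan equation with abelian
coefficients. An obstruction should contract trivially with solutions having
nonabelian coefficients too, as long as Hodge theory controls those
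solutions.
\end{quote}

The solutions in question, which we call \emph{cocycles}, have the shape
$\omega=\theta+x$. Here $\theta$ is the Higgs field of a harmonic bundle and
$x$ takes values in a bundle of nilpotent differential graded Lie algebras
(Definition \ref{def}). Each cocycle defines a twisted Dolbeault operator
$D_\omega$. As in \cite{Cl}, there are two cases.

\begin{quotation}
Case One (Theorem \ref{main}): If $\kappa$ is an obstruction to deforming
$M$, or a pair $(M,Y)$, over any Artinian base, then the contraction
$\iota_\kappa\omega$ is $D_\omega$-exact for every cocycle $\omega$.

Case Two (Theorem \ref{semi}): Every cocycle of the pair defines a
semiregularity map on $H^1(N_{Y\backslash M})$. Its value on an obstruction
to moving $Y$ depends only on the deformation of $M$, and is zero if $M$ is
held fixed.
\end{quotation}

\noindent With constant one-dimensional coefficients, Case One gives Theorems
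10.1 and 14.1 of \cite{Cl}. Other coefficients give the following.

\begin{enumerate}
\item For every semistable Higgs bundle $(E,\phi)$ with vanishing Chern
classes, $\phi:H^2(T_M)\to H^2(\End E)$ kills $\Obs(M)$ (Corollary
\ref{higgs}).
\item For every holomorphic map $f$ from $M$ to a smooth quotient $B$ of a
bounded symmetric domain, $df:H^2(T_M)\to H^2(f^*T_B)$ kills $\Obs(M)$,
whether or not $f$ deforms with $M$ (Corollary \ref{maps}).
\item Suppose $f:M\to B$ is a submersion whose fibers are connected and have
trivial canonical bundle, and no finite \'etale cover of $B$ has a ball
quotient as a factor. Then $M$ is unobstructed. So is every compact Kuga
fiber variety (Theorem \ref{CY}). When $B$ is a point this is the
Bogomolov--Tian--Todorov theorem.
\end{enumerate}

The gain does not depend on a fundamental group. In \S\ref{compare} we give a
simply connected fourfold for which the old bound is all of $H^2(T_M)\neq0$
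and the new bound is zero. We also show there that the new bound can be
nonzero and exact, but is not always exact. In \S\ref{necessity} we show that
neither hypothesis in (1) can be removed, and that (3) fails over curves. We
also show that Case One, unlike the abelian principle, fails if one assumes
only that the Fr\"olicher spectral sequence degenerates. We do not treat the
noncompact submanifolds of \cite[\S13]{Cl}.

Several ingredients are borrowed. Conjugating the de Rham differential by the
exponential of a contraction is the method of \cite{Cl}. The operators
$D''+\lambda D'$ are the $\lambda$-connections of Deligne and Simpson
\cite{S2}. Lemma \ref{residue} is a version of the standard argument that an
inclusion of differential graded Lie algebras which is injective on
cohomology has unobstructed homotopy fiber (\cite{IM}, \cite{M2}; compare
\cite{KKP}). Section \ref{torsion} uses the formality argument of
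\cite{DGMS}, \cite{GM}, \cite{S1}. On $H^1(T_M)$, contraction with a Higgs
field is the nonabelian Kodaira--Spencer map of \cite{Ch}, \cite{FS},
\cite{HSZ}, and Simpson \cite{S3} studied such classes for higher nonabelian
coefficients. What is new here is the vanishing on obstructions.

Part \ref{part1} sets up the formal calculus. Part \ref{part2} proves the
theorems and discusses examples. Part \ref{part3} supplies the one
Hodge-theoretic input and the identities for contractions.

We use the following notation. $Y\subseteq M$ is a closed complex
submanifold, possibly empty or disconnected, with normal bundle
$N=N_{Y\backslash M}$, and $T_{Y|M}=\ker(T_M\to N)$. Smooth $E$-valued forms
are denoted $A^*_M(E)$, and $\alpha|_Y$ is the pull-back of $\alpha$ to $Y$.
For $\zeta=\beta\otimes v\in A^{0,k}_M(T_M)$ we put
$\iota_\zeta\alpha=\beta\wedge(v\lrcorner\,\alpha)$. This derivation of
degree $k-1$ is written $\langle\zeta|\ \rangle$ in \cite{Cl}. Signs follow
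the Koszul rule. Except in Proposition \ref{frol}, $M$ is compact K\"ahler.

\part{Formal theory with nonabelian coefficients}\label{part1}

\section{Kuranishi data and obstructions}\label{kur}

Let $R$ be a local Artinian $\C$-algebra with maximal ideal $\fm$, and let
$J\subseteq\fm$ be an ideal with $\fm J=0$. We recall some facts from
\cite[\S\S9, 11, 14]{Cl}. The differential graded Lie algebra
\[
\cK^*=\ker\big(A^{0,*}_M(T_M)\to A^{0,*}_Y(N)\big)
\]
computes $H^*(T_{Y|M})$. A deformation of $(M,Y)$ over $R/J$ is given by an
element $\xi\in\cK^1\otimes\fm$ such that
\begin{equation}\label{kappa}
\kappa:=\db\xi-\tfrac12[\xi,\xi]\in\cK^2\otimes J .
\end{equation}
The form $\kappa$ is $\db$-closed, and its class is the obstruction to
extending the deformation over $R$. Its images in $H^2(T_M)\otimes J$ and
$H^2(T_Y)\otimes J$ are the obstructions for $M$ and for $Y$ separately. The
components of all such classes span a subspace
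$\Obs(M,Y)\subseteq H^2(T_{Y|M})$.

Suppose an extension $M_R$ of the deformation of $M$ is given. Then the
obstruction to extending $Y$ inside $M_R$ is a class
$\nu\in H^1(N)\otimes J$. Up to sign, $\{\kappa\}$ is the image of $\nu$
under the coboundary $H^1(N)\to H^2(T_{Y|M})$.

\section{Coefficient systems and cocycles}

A semisimple flat bundle $E$ on a compact K\"ahler manifold has a harmonic
metric, and every flat bundle with a harmonic metric is semisimple \cite{Co}.
The metric splits the flat connection as $D'+D''$, where
\[
D''=\db+\theta_E,\qquad D'=\partial+\overline\theta_E .
\]
Here $\partial+\db$ is a metric connection, $\theta_E\in A^{1,0}(\End E)$ is
the Higgs field, and $\overline\theta_E$ is its adjoint. We use these facts
from \cite[\S\S1, 2]{S1}.

\begin{enumerate}
\item[(H1)] $(D')^2=(D'')^2=D'D''+D''D'=0$, and $\partial\theta_E=0$.
\item[(H2)] The operators $\partial,\db,\theta_E,\overline\theta_E$ do not
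depend on the harmonic metric. They are compatible with tensor products and
holomorphic pull-backs, and they commute with flat bundle maps.
\item[(H3)] Every de Rham class has a representative killed by $D'$ and
$D''$. The inclusion $(\ker D',D'')\to(A^*(E),D'')$ is a quasi-isomorphism.
\end{enumerate}

\begin{definition}\label{def}
A \emph{coefficient system} on $(M,Y)$ consists of:
\begin{enumerate}
\item[(a)] a graded semisimple flat bundle $\fp=\bigoplus_{i\in\Z}\fp^i$ of
finite rank on $M$, with a flat bracket and a flat differential $\delta$
making it a bundle of differential graded Lie algebras;
\item[(b)] a flat nilpotent differential graded ideal $\fn\subseteq\fp$, and
a flat differential graded subalgebra $\fq\subseteq\fp|_Y$;
\item[(c)] a form $\theta\in A^{1,0}_M(\fp^0)$ such that
$\theta_\fp=\ad\theta$, the form $\theta|_Y$ has values in $\fq$, and
$\partial\theta=\db\theta=\delta\theta=[\theta,\theta]=0$.
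\end{enumerate}
Put
\[
\cA=\{\alpha\in A^*_M(\fp):\ \alpha|_Y\in A^*_Y(\fq)\},
\]
graded by total degree. A \emph{cocycle} is a form $\omega=\theta+x$, where
$x\in\cA^1$ has values in $\fn$, such that
\begin{equation}\label{MC}
(\db+\delta)\omega+\tfrac12[\omega,\omega]=0 .
\end{equation}
Its twisted differential is $D_\omega=\db+\delta+\ad\omega$, and
$D_\omega^2=0$.
\end{definition}

By (H2), the operators $\partial$, $\db$, $D'$, $D''$ are derivations of the
graded Lie algebra $\cA$. So is $\iota_\zeta$ for $\zeta\in\cK^*$, since
$\zeta$ is tangent to $Y$.

\begin{lemma}\label{chain}
For $\zeta\in A^{0,k}_M(T_M)$ we have
$D_\omega(\iota_\zeta\omega)=\iota_{\db\zeta}\,\omega$.
\end{lemma}

\begin{proof}
Apply the derivation $\iota_\zeta$ to (\ref{MC}) and use
$[\db,\iota_\zeta]=\iota_{\db\zeta}$.
\end{proof}

So each cocycle gives a linear map
\begin{equation}\label{pairing}
H^2(T_{Y|M})\to H^2(\cA,D_\omega),\qquad
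\{\zeta\}\mapsto\{\iota_\zeta\omega\}.
\end{equation}
Let $\Ann(M,Y)$ be the intersection of the kernels of these maps, over all
coefficient systems and all cocycles. We write $\Ann(M)$ if $Y$ is empty.

For instance, take $\fp=\fn=\C$ in degree $1-p-q$, with $\fq=0$ and
$\theta=0$. Every $\db$-closed $(p,q)$-form with zero pull-back to $Y$ is
then a cocycle, and (\ref{pairing}) is the pairing of
\cite[Theorem 14.1]{Cl}. In particular $\Ann(M)\subseteq\Ann_{ab}(M)$.

\section{The Lie algebra of formal vector fields}

The proof in \cite{Cl} begins by extending a given class over the deformed
manifold. A nonabelian cocycle need not extend. We therefore work with vector
fields on all of $\cA[1]$, and evaluate them at $x$ only at the end.

Filter $\fp$ by the flat ideals $W^0=\fp$, $W^1=\fn$, and $W^{j+1}=[\fn,W^j]$
for $j\geq1$. This induces a finite filtration $W$ of $\cA$ with
$[W^i,W^j]\subseteq W^{i+j}$, and all the derivations above preserve it. Let
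\[
\fc=\prod\nolimits_{k\geq0}\Hom_W\big(S^k(\cA[1]),\cA[1]\big),
\]
where $\Hom_W$ denotes the graded symmetric $\C$-multilinear maps sending
$W^{j_1}\times\dots\times W^{j_k}$ into $W^{j_1+\dots+j_k}$. The factor $k=0$
is $\cA[1]$ itself. We write an element of $\fc$ as a formal vector field
$u(y)=\sum_k u_k(y,\dots,y)/k!$. The bracket of vector fields makes $\fc$ a
graded Lie algebra. For $u$ of degree zero it reads
\begin{equation}\label{bracket}
[u,v](y)=v'(y)\,u(y)-u'(y)\,v(y),
\end{equation}
where $u'(y)z=\sum_k u_{k+1}(z,y,\dots,y)/k!$. Since $W$ is finite, these
series become finite sums when $y\in W^1\cA^1$.

Let $\lambda$ be a formal variable. By (H1), $D_\lambda=D''+\delta+\lambda D'$
is a derivation of square zero. Hence
\[
Q(y)=D_\lambda y+\tfrac12[y,y]
\]
defines an element $Q\in\fc^1[[\lambda]]$ with $[Q,Q]=0$. Let $Q_0$ be its
value at $\lambda=0$. For a cocycle $\omega=\theta+x$ we have
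\begin{equation}\label{zero}
Q_0(x)=0,\qquad Q_0'(x)=D_\omega .
\end{equation}

\begin{proposition}\label{free}
The cohomology of $\big(\fc[[\lambda]],[Q,\ ]\big)$ has no $\lambda$-torsion.
\end{proposition}

The proof is in \S\ref{torsion}.

\section{Gauge transformations with poles}

The group $\exp(\fc^0((\lambda))\otimes\fm)$ acts on
$\fc((\lambda))\otimes R$ by $e^u\cdot v=e^{\ad u}v$. Take $\xi$ and $\kappa$
as in (\ref{kappa}), and put
\[
\iota=\iota_\xi,\qquad L=[\iota,\partial],\qquad \eta=\iota\theta .
\]
We view $\iota$ as a linear vector field and $\eta$ as a constant one. Both
lie in $\fc^0\otimes\fm$.

\begin{lemma}\label{gauge}
For $g=e^{\eta/\lambda}e^{\iota/\lambda}$ we have
\[
(g\cdot Q)(y)=Q(y)-Ly+D'\eta+\lambda^{-1}\iota_\kappa(\theta+y).
\]
\end{lemma}

\begin{proof}
By (\ref{bracket}), $e^{\iota/\lambda}$ sends $v(y)$ to
$e^{-\iota/\lambda}v(e^{\iota/\lambda}y)$, and $e^{\eta/\lambda}$ sends
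$v(y)$ to $v(y+\eta/\lambda)$. Since $\iota$ is a derivation of the bracket,
\begin{equation}\label{gQ}
(g\cdot Q)(y)=\widetilde D(y+\eta/\lambda)
+\tfrac12[y+\eta/\lambda,\,y+\eta/\lambda],
\end{equation}
where $\widetilde D=e^{-\iota/\lambda}D_\lambda e^{\iota/\lambda}$. From
(\ref{id1}) we get
\[
[D_\lambda,\iota]=\iota_{\db\xi}-\ad\eta-\lambda L,\qquad
[[D_\lambda,\iota],\iota]=-\lambda\,\iota_{[\xi,\xi]},
\]
and the next commutator is zero. Thus
\[
\widetilde D=D_\lambda-L+\lambda^{-1}(\iota_\kappa-\ad\eta).
\]
In (\ref{gQ}) the two terms $\pm\lambda^{-1}[\eta,y]$ cancel, which gives the
stated terms in $y$. By (\ref{id2}) and (\ref{id3}), the constant term is
\[
\lambda^{-1}\widetilde D\eta+\tfrac12\lambda^{-2}[\eta,\eta]
=D'\eta+\lambda^{-1}(\db\eta-L\eta)
=D'\eta+\lambda^{-1}\iota_\kappa\theta .\qedhere
\]
\end{proof}

So $g\cdot Q$ has at most a simple pole, and the obstruction appears in its
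residue.

\begin{lemma}\label{residue}
Let $g\in\exp(\fc^0((\lambda))\otimes\fm)$ and $c\in\fc^1\otimes J$ satisfy
$g\cdot Q-\lambda^{-1}c\in\fc[[\lambda]]\otimes R$. Then $c=[u,Q_0]$ for some
$u\in\fc^0\otimes J$.
\end{lemma}

\begin{proof}
Write $d=[Q,\ ]$. Proposition \ref{free} gives, for each integer $k$:
\begin{enumerate}
\item[$(*)$] If $w\in\fc^0((\lambda))$ and $dw\in\lambda^k\fc[[\lambda]]$,
then $w$ is the sum of an element of $\lambda^k\fc^0[[\lambda]]$ and a
$d$-closed element.
\end{enumerate}
Let $\mathcal H=\exp(\fc^0[[\lambda]]\otimes\fm)$ and
$\mathcal S=\exp(Z\otimes\fm)$, where $Z$ is the Lie algebra of $d$-closed
elements of $\fc^0((\lambda))$. The group $\mathcal H$ preserves
$\fc[[\lambda]]\otimes R$, and $\mathcal S$ fixes $Q$.

Suppose $I\subseteq\fm$ is an ideal with $\fm I=0$, and that $g$ lies in
$\mathcal H\mathcal S$ modulo $I$. Lifting the two factors, we can write
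$g=he^ws$ with $h\in\mathcal H$, $s\in\mathcal S$ and
$w\in\fc^0((\lambda))\otimes I$. Then
\begin{equation}\label{hws}
g\cdot Q=h\cdot Q-dw .
\end{equation}
If $g\cdot Q$ has no pole, then neither has $dw$. By $(*)$ with $k=0$ we get
$e^w\in\mathcal H\mathcal S$, and so $g\in\mathcal H\mathcal S$. Induction on
the length of the ring now shows that, over any Artinian base, $g$ lies in
$\mathcal H\mathcal S$ whenever $g\cdot Q$ has no pole.

Apply this over $R/J$. We obtain (\ref{hws}) with $I=J$, so
$dw+\lambda^{-1}c$ has no pole. By $(*)$ with $k=-1$ we may replace $w$,
without changing $dw$, by a series with at most a simple pole. If $u$ is its
residue, then $c=-[Q_0,u]=[u,Q_0]$.
\end{proof}

\part{Nonabelian cohomology and obstructions}\label{part2}

\section{Annihilation of obstructions by cocycles}

\begin{theorem}\label{main}
Let $M$ be a compact K\"ahler manifold and $Y$ a closed submanifold, possibly
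empty. Let $\kappa$ be the obstruction (\ref{kappa}) to extending a
deformation of $(M,Y)$ from $R/J$ to $R$. Then, for every coefficient system
and every cocycle $\omega$,
\[
\{\iota_\kappa\omega\}=0\in H^2(\cA,D_\omega)\otimes J .
\]
That is, $\Obs(M,Y)\subseteq\Ann(M,Y)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{gauge} and \ref{residue}, there is $u\in\fc^0\otimes J$ with
\[
\iota_\kappa(\theta+y)=[u,Q_0](y).
\]
Write $\omega=\theta+x$. Since $x\in W^1\cA^1$, we may set $y=x$. Then
(\ref{bracket}) and (\ref{zero}) give $\iota_\kappa\omega=D_\omega(u(x))$.
\end{proof}

For constant coefficients with $\theta=0$, the proof needs only the
$\partial\db$-lemma on $M$ and on $Y$.

\begin{corollary}\label{higgs}
Let $\alpha$ be a K\"ahler class on $M$ and $m=\dim M$. Let $(E,\phi)$ be a
semistable Higgs bundle with
$c_1(E)\alpha^{m-1}=\mathrm{ch}_2(E)\alpha^{m-2}=0$. Then $\Obs(M)$ lies in
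the kernel of
\[
\phi:H^2(T_M)\to\mathbb H^2\big(\End E\otimes\Omega^*_M,\ad\phi\big),
\]
and hence in the kernel of $\phi:H^2(T_M)\to H^2(\End E)$.
\end{corollary}

\begin{proof}
Such a bundle has a filtration by Higgs subbundles whose quotients are
harmonic bundles (\cite[Theorem 2]{S1} for projective $M$,
\cite[Theorem 1.1]{NZ} in general). Identify $E$ with $\mathrm{gr}\,E$ by a
smooth splitting. Let $\fp\subseteq\End(\mathrm{gr}\,E)$ consist of the
endomorphisms preserving the filtration, and $\fn$ of those inducing zero on
the quotients. Let $\db+\theta$ be the Higgs structure of $\mathrm{gr}\,E$.
Then the Higgs structure of $E$ is $\db+\omega$ for a cocycle $\omega$ whose
$(1,0)$-part is $\phi$. The complex $(\cA,D_\omega)$ is a subcomplex of the
Dolbeault complex computing the displayed hypercohomology, and
$\iota_\kappa\omega=\iota_\kappa\phi$. For the last assertion, project
$\End E\otimes\Omega^*_M$ onto its term of degree zero.
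\end{proof}

The next corollary is the simplest constraint that comes from products.

\begin{corollary}\label{products}
Let $\alpha_1,\dots,\alpha_r$ be $\db$-closed forms of pure type. Let
$f_1,\dots,f_s$ be bihomogeneous polynomials, having only linear and
quadratic terms, in graded commuting variables $u_i$ of the same bidegrees as
the $\alpha_i$. Suppose $f_j(\alpha)=\db\gamma_j$ with $\gamma_j$ of pure
type. Let $\{\kappa\}\in\Ann(M)$, for example $\{\kappa\}\in\Obs(M)$. Then
there are forms $\beta_i$ of pure type with
$\db\beta_i=\iota_\kappa\alpha_i$ such that all the forms
\[
\iota_\kappa\gamma_j+\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}
f_j(\alpha+\varepsilon\beta)
\]
are $\db$-exact.
\end{corollary}

\begin{proof}
Let $\Lambda$ be the free graded commutative algebra on generators $u_i,w_j$,
with $du_i=0$ and $dw_j=f_j(u)$. It is the Chevalley--Eilenberg algebra of a
finite-dimensional nilpotent differential graded Lie algebra $\fn$. Take
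constant coefficients $\fp=\fn$ and $\theta=0$. Cocycles are then the same as
morphisms of differential graded algebras $\varphi:\Lambda\to(A^*_M,\db)$.
Up to a shift, $(\cA,D_\omega)$ is the complex of $\varphi$-derivations, and
$\iota_\kappa\omega$ corresponds to $\iota_\kappa\circ\varphi$. Define
$\varphi(u_i)=\alpha_i$ and $\varphi(w_j)=\gamma_j$. We obtain a
$\varphi$-derivation $h$ of degree zero with
$\iota_\kappa\varphi=\db h-hd$, and we may replace $h$ by its component of
bidegree $(-1,1)$. Put $\beta_i=h(u_i)$. The displayed form is $\db h(w_j)$.
\end{proof}

\section{Nonabelian semiregularity}

By Lemma \ref{chain}, contraction with a cocycle $\omega$ maps the first of
the following exact sequences of complexes to the second:
\begin{gather*}
0\to\cK^*\to A^{0,*}_M(T_M)\to A^{0,*}_Y(N)\to0,\\
0\to\cA\to A^*_M(\fp)\to A^*_Y(\fp/\fq)\to0 .
\end{gather*}
In particular it defines a map
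$\sigma_\omega:H^1(N)\to H^1\big(A^*_Y(\fp/\fq),D_\omega\big)$.

\begin{theorem}\label{semi}
Let $M_R$ be a deformation of $M$ over $R$. Take two deformations of $Y$
inside $M_{R/J}$, and let $\nu,\nu'\in H^1(N)\otimes J$ be the obstructions
to extending them inside $M_R$. Then $\sigma_\omega(\nu)=\sigma_\omega(\nu')$
for every cocycle $\omega$. In particular $\sigma_\omega(\nu)=0$ if $Y$ has
some deformation inside $M_R$, as it does when $M_R$ is trivial.
\end{theorem}

\begin{proof}
Place the two deformations over $0$ and $\infty$ in $\PP^1$. This deforms the
pair $(M\times\PP^1,\,Y\times\{0,\infty\})$ over $R/J$. Up to sign, its
obstruction is the coboundary of $(\nu,\nu')$. Apply Theorem \ref{main} to
the pull-back of $\omega$. By the long exact sequence,
$(\sigma_\omega(\nu),\sigma_\omega(\nu'))$ is the image of a class in
$H^1(A^*_{M\times\PP^1}(\fp),D_\omega)\otimes J$. So its two entries are the
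restrictions to $0$ and $\infty$ of a single class in the cohomology of
$A^*_{Y\times\PP^1}(\fp/\fq)\otimes J$.

Let $h$ be the Fubini--Study form. The inclusion
\[
A^*_Y(\fp/\fq)\oplus h\wedge A^*_Y(\fp/\fq)\to A^*_{Y\times\PP^1}(\fp/\fq)
\]
is a quasi-isomorphism for $D_\omega$. Indeed, filtering by $W$ removes
$\ad x$. Filtering next by holomorphic degree plus degree in $\fp$ removes
$\ad\theta$ and $\delta$. What remains is the K\"unneth formula for $\db$.
The two restriction maps agree on the source of this inclusion, so they agree
on cohomology.
\end{proof}

\section{Calabi--Yau fibrations}

Let $\Omega$ be a bounded symmetric domain and $B=\Gamma\backslash\Omega$ its
quotient by a discrete group acting freely. The complexified Lie algebra of
$\mathrm{Aut}(\Omega)$ gives a flat bundle of Lie algebras $\fg$ on $B$. It
is a polarized variation of Hodge structure
\[
\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1,\qquad \fg_0=[\fg_{-1},\fg_1].
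\]
Its Higgs field is $\ad\theta$, where $\theta:T_B\to\fg_{-1}$ is an
isomorphism, and the values of the adjoint form $\overline\theta$ span
$\fg_1$ (see \cite{Z}). Since $\ad$ is injective, $\theta$ satisfies the
identities in Definition \ref{def}(c).

\begin{corollary}\label{maps}
For every holomorphic map $f:M\to B$, the space $\Obs(M)$ lies in the kernel
of $df:H^2(T_M)\to H^2(f^*T_B)$.
\end{corollary}

\begin{proof}
Take $\fp=f^*\fg$, $\fn=0$ and $\omega=f^*\theta$. Give
$A^{p,q}_M(f^*\fg_j)$ the \emph{weight} $p+j$. The differential $D_\omega$
preserves weights. The summand of weight $-1$ is the Dolbeault complex of
$f^*\fg_{-1}\cong f^*T_B$, and $\iota_\kappa\omega=df(\kappa)$ lies in it.
\end{proof}

Now suppose $\Gamma$ is a cocompact torsion-free lattice in a connected
linear semisimple group $G$, without compact factors, whose symmetric space
is $\Omega$. Call a local system on $B$ \emph{homogeneous} if it is a direct
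sum of tensor products $E\otimes U$, where $E$ is the restriction to $\Gamma$
of a representation of $G$ and $U$ is unitary. The bundle $\fg$ acts flatly
on such a system. The standard metric on $E$ is harmonic \cite{Z}, and the
Higgs field and its adjoint are the actions of $\theta$ and
$\overline\theta$.

\begin{theorem}\label{CY}
Let $f:M\to B$ be a holomorphic submersion from a compact K\"ahler manifold
onto a quotient of a bounded symmetric domain. Suppose the fibers are
connected, of dimension $n\geq1$, with trivial canonical bundle. Assume one
of the following:
\begin{enumerate}
\item[(i)] $R^nf_*\C$ becomes homogeneous on a finite \'etale cover of $B$;
\item[(ii)] no finite \'etale cover of $B$ has as a direct factor a quotient
of a complex ball of dimension $\geq1$.
\end{enumerate}
Then $M$ is unobstructed.
\end{theorem}

Condition (i) holds for compact Kuga fiber varieties, whose monodromy is by
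definition restricted from a representation of $G$, possibly multiplied by a
compact group.

\begin{proof}
Pull-back to a finite \'etale cover is injective on $H^2(T_M)$ and sends
obstructions to obstructions. So we may pass to finite covers of $B$.

We first show that (ii) implies (i). After passing to a cover,
$\Gamma=\prod\Gamma_i$, where $\Gamma_i$ is an irreducible lattice in an
algebraically simply connected group $G_i$ of real rank at least two without
compact factors. The system $R^nf_*\C$ is a polarizable variation of Hodge
structure, hence semisimple, hence a sum of external tensor products of
representations of the $\Gamma_i$. By Margulis superrigidity
(\cite[Chapter VII]{Mar}, \cite[Chapter 16]{Mo}), each of these has the form
$\gamma\mapsto\rho(\gamma)c(\gamma)$ on a subgroup of finite index. Here
$\rho$ is a representation of $G_i$, and $c$ takes values in a compact group
centralizing $\rho(G_i)$. Decomposing $\rho$ into isotypic components gives
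(i).

Now assume that $V=(R^nf_*\C)^\vee$ is homogeneous. Write
$V=\bigoplus_{p=0}^nV_{-p}$, with $V_{-p}$ dual to $H^{p,n-p}$ of the fibers.
The Hodge metric on $V$ is harmonic too. By (H2), therefore, $\theta$ lowers
the index by one and $\overline\theta$ raises it by one. Hence
$\fg_jV_k\subseteq V_{j+k}$. From now on we pull $\fg$, $V$ and $\theta$ back
to $M$, and give $A^{p,q}_M(V_k)$ the weight $p+k$. The operators $D''$ and
$D'$ have weights $0$ and $1$.

Because $M$ is K\"ahler, $Rf_*\C$ is the sum of its shifted cohomology
sheaves \cite{De}. So there is a class in $H^n(M,V)$ restricting on each
fiber $F$ to the identity element of $H^n(F)\otimes H^n(F)^\vee$. By (H3),
represent it by a form killed by $D'$ and $D''$, and let $\tau$ be the
component of weight zero of this form. Then $D'\tau=D''\tau=0$. Since the
identity has weight zero, $\tau$ still restricts to it. So the component
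$\tau^{n,0}\in A^{n,0}_M(V_{-n})$ restricts on each fiber to a nonzero
holomorphic $n$-form with values in the line $V_{-n}$. As $K_F$ is trivial,
this restriction vanishes nowhere.

Let $\fp=\fg\ltimes\fn$, where $\fn$ is the abelian ideal $V$ placed in
degree $1-n$. Then $\omega=\theta+\tau$ is a cocycle of weight zero.
Contraction with $\omega$ maps $A^{0,*}_M(T_M)$ to the summand of
$(\cA,D_\omega)$ of weight $-1$, which is
\[
C=A^{0,*}_M(\fg_{-1})\oplus\bigoplus\nolimits_{p=0}^{n-1}A^{p,*}_M(V_{-p-1}).
\]
Let $C'\subseteq C$ consist of the $V$-valued forms whose component with
$p=n-1$ maps to zero in $A^{0,*}_M(\Omega^{n-1}_{M/B}\otimes V_{-n})$. On
$V$-valued forms $D_\omega=\db+\theta$, and $\theta$ comes from $B$. So $C'$
is a subcomplex. The composite chain map $A^{0,*}_M(T_M)\to C/C'$ is induced
by the smooth bundle map
\[
T_M\to\fg_{-1}\oplus\big(\Omega^{n-1}_{M/B}\otimes V_{-n}\big),\qquad
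v\mapsto\big(\theta(v),\ v\lrcorner\,\tau^{n,0}\big).
\]
The first component is surjective with kernel $T_{M/B}$, and the second is an
isomorphism on $T_{M/B}$. So the composite is an isomorphism of complexes.
Therefore (\ref{pairing}) is injective, and Theorem \ref{main} gives
$\Obs(M)=0$.
\end{proof}

\section{Comparison with the abelian bound}\label{compare}

Let $A$ be an abelian surface with linear coordinates $z_1,z_2$, and let
$\sltwo=H^0(T_{\PP^1})$. In all the examples below we take
\begin{equation}\label{ring}
R=\C[a,b]/(a^2,b^2),\qquad J=(ab).
\end{equation}
On any product having $A\times\PP^1$ as a factor, and for $v,w\in\sltwo$, the
datum $\xi=a\,d\bar z_1\otimes v+b\,d\bar z_2\otimes w$ has obstruction
$-ab\,d\bar z_1d\bar z_2\otimes[v,w]$. This gives the classical inclusion
\begin{equation}\label{KS}
H^2(\cO_A)\otimes\sltwo\subseteq\Obs .
\end{equation}

\begin{proposition}
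Let $S$ be the blow-up of $\PP^2$ at three non-collinear points, and let
$M=S\times F$.
\begin{enumerate}
\item[(i)] If $F$ is a K3 surface, then $\Ann_{ab}(M)=H^2(T_M)$ has dimension
two, while $\Ann(M)=0$.
\item[(ii)] If $F=A\times\PP^1$, then $\Ann_{ab}(M)$ has dimension five,
while $\Ann(M)=\Obs(M)$ has dimension three.
\end{enumerate}
\end{proposition}

\begin{proof}
The surface $S$ is toric. The space $\ft=H^0(T_S)$ is the Lie algebra of its
torus, and $T_S$ has no higher cohomology. Let the form $\bar\sigma$ generate
$H^2(\cO_F)=H^2(\cO_M)$. Then $H^2(T_M)=\bar\sigma\ft\oplus H^2(T_F)$. All
cohomology of $S$ has type $(p,p)$, so $\bar\sigma\ft\subseteq\Ann_{ab}(M)$.
We claim that $\bar\sigma\ft\cap\Ann(M)=0$.

Let $D_1,\dots,D_6$ be the hexagon of invariant $(-1)$-curves, with defining
sections $s_i$. Choose metrics such that $|s_i|=1$ outside a small
neighborhood of $D_i$. For $v\in\ft$ put
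\[
\varphi_i=\partial\log|s_i|^2,\qquad e_i=\db\varphi_i,\qquad
\mu_i=\varphi_i(v).
\]
The form $e_i$ extends smoothly over $D_i$, and so does $\mu_i$ because $v$
is tangent to $D_i$. We have $v\lrcorner\,e_i=-\db\mu_i$. There are two kinds
of relations among the $e_i$. If $D_i\cap D_j=\emptyset$, then $e_ie_j=0$,
and also $\mu_ie_j=0$. If $\chi$ is a character with divisor $\sum m_iD_i$,
then $\sum m_ie_i=\db\gamma_\chi$, where
$\gamma_\chi=\sum m_i\varphi_i-d\log\chi$ is smooth.

Suppose $\kappa=\bar\sigma\otimes v$ lies in $\Ann(M)$, and apply Corollary
\ref{products} to all these relations at once. Up to exact forms,
$\beta_i=(c_i-\mu_i)\bar\sigma$ for some constants $c_i$. The quadratic
relations say that $(c_ie_j+c_je_i)\bar\sigma$ is exact whenever $D_i$ and
$D_j$ are disjoint. Disjoint $(-1)$-curves have independent classes, so all
$c_i$ vanish. The linear relations now say that
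\[
\iota_\kappa\gamma_\chi+\sum m_i\beta_i=-d\log\chi(v)\,\bar\sigma
\]
is exact for every $\chi$. Hence $v=0$, proving the claim.

In case (i), $H^2(T_F)=0$ and we are done. In case (ii),
$H^2(T_F)=H^2(T_A)\oplus\bar\sigma\,\sltwo$. The second summand acts
trivially on cohomology, and the first is detected by $dz_1$ and $dz_2$. So
$\Ann_{ab}(M)=\bar\sigma(\ft\oplus\sltwo)$. By (\ref{KS}), Theorem \ref{main}
and the claim, $\Obs(M)=\Ann(M)=\bar\sigma\,\sltwo$.
\end{proof}

The equality $\Obs(M)=\Ann(M)$ does not hold in general. Let $M=F\times\PP^1$
with $F$ a K3 surface. It is unobstructed, since $H^1(T_M)=H^1(T_F)$. Let
$\omega$ be a cocycle on $M$ and $v\in\sltwo$. By (\ref{KS}) and Theorem
\ref{main}, the form $d\bar z_1d\bar z_2\wedge\iota_v\omega$ is exact on
$M\times A$. Multiplying by $dz_1dz_2$ and integrating over $A$ shows that
$\iota_v\omega$ is exact on $M$. So $\bar\sigma\wedge\iota_v\omega$ is exact,
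and $\Ann(M)=\bar\sigma\,\sltwo\neq0$.

\section{Necessity of the hypotheses}\label{necessity}

Corollary \ref{higgs} needs both of its assumptions. On $A\times\PP^1$ take
$E=\cO(-1)\oplus\cO(1)$, with $\phi$ given by an isomorphism
$\cO(-1)\to\cO(1)\otimes\Omega^1_{\PP^1}$. The Chern classes of $E$ vanish.
But $\phi$ embeds $T_{\PP^1}$ as a direct summand of $\End E$, so it is
injective on the obstructions (\ref{KS}).

Next let $M$ be obstructed with ample canonical bundle \cite{V}, and take
$E=\cO_M\oplus T_M$ with the tautological field
$\cO_M\to T_M\otimes\Omega^1_M$. An invariant subsheaf of smaller rank lies
in $T_M$, which is semistable of negative slope by the theorem of Aubin and
Yau. So $(E,\phi)$ is stable. But $\phi$ embeds $T_M$ as a direct summand of
$\End E$, so it kills no nonzero obstruction.

\begin{proposition}
There is an obstructed projective manifold which is a smooth family of
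abelian fourfolds over a curve of genus at least two.
\end{proposition}

\begin{proof}
Let $\mathcal X\to C$ be a universal family of abelian surfaces with
quaternionic multiplication over a compact Shimura curve of genus at least
three. Its first cohomology is the sum of two copies of a uniformizing local
system of rank two. So the Kodaira--Spencer map is a nonzero map
$T_C\to T_C^{\oplus4}$, and is split injective. The same then holds for the
Kodaira--Spencer map $T_Z\to R^1f_*T_{X/Z}$ of the product family
\[
f:X=\mathcal X\times\mathcal X\to Z=C\times C .
\]

We construct an obstructed curve in $Z$. Choose independent sections
$\alpha_1,\alpha_2,\alpha_3$ of $K_C$, the first two without common zeros.
Choose $v\in H^1(\cO_C)$ whose Serre pairings with them are $0,0,1$. Let $P$
be a line bundle of large degree on $C$, with general sections $t_1,t_2,t_3$.
By Bertini's theorem, the section
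$s=\alpha_1\boxtimes t_1+\alpha_2\boxtimes t_2$ of the ample bundle
$K_C\boxtimes P$ defines a smooth connected curve $B$. It maps onto $C$, so
its genus is at least two.

With $R$ and $J$ as in (\ref{ring}), deform $K_C\boxtimes P$ by the class
$av$ on the first factor. Since $v\cdot s=0$, the section
$s+b\,\alpha_3\boxtimes t_3$ lifts over $R/J$, and its zero scheme deforms
$B$. The extensions of the line bundle over $R$ are given by the classes
$av+ab(v_1,v_2)$ with $(v_1,v_2)\in H^1(\cO_Z)$. For each of them, the
obstruction to extending the section is
\[
t_3+\langle v_1,\alpha_1\rangle t_1+\langle v_1,\alpha_2\rangle t_2\neq0
\quad\text{in}\quad H^1(K_C\boxtimes P)=H^0(P).
\]
So this deformation of $B$ has a nonzero obstruction
$\nu\in H^1(N_{B\backslash Z})$.

Put $M=f^{-1}(B)$. The obstruction of the induced deformation of $M$ is, up
to sign, the coboundary of $f^*\nu$ in $H^2(T_M)$. Suppose it vanishes. Then
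$f^*\nu$ comes from some $\zeta\in H^1(T_X|_M)$. By averaging we may take
$\zeta$ invariant under fiberwise inversion. Inversion acts by $-1$ on
$R^1f_*\cO_M$, so the image of $\zeta$ in $H^1(M,f^*T_Z)$ is $f^*\zeta_0$ for
some $\zeta_0\in H^1(T_Z|_B)$. The coboundary of $f^*\zeta_0$ in
$H^2(T_{M/B})$ is therefore zero. As $B$ is a curve, $H^1(B,R^1f_*T_{M/B})$
is a subspace of $H^2(T_{M/B})$, and this coboundary is the image of
$\zeta_0$ under the Kodaira--Spencer map. Split injectivity gives
$\zeta_0=0$. Hence $f^*\nu=0$, and so $\nu=0$, a contradiction.
\end{proof}

\begin{proposition}\label{frol}
There is a compact complex fivefold $M$ whose Fr\"olicher spectral sequence
degenerates at $E_1$, and for which the conclusion of Theorem \ref{main}
fails with $Y$ empty, $\theta=0$ and constant coefficients.
\end{proposition}

\begin{proof}
Let $\Sigma$ be an elliptic curve with linear coordinate $z$. For small $a,b$
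put $\tau_1=i$ and $\tau_2=i+a$. Let $\Z^2$ act on
$(\C^2\setminus0)^2\times\Sigma$ through the generators
\begin{align*}
g_1(p,q,z)&=\big(\mathrm{diag}(e^{2\pi i\tau_1},e^{2\pi i\tau_2})\,p,\ q,\
z+ib\big),\\
g_2(p,q,z)&=\big(p,\ \mathrm{diag}(e^{-2\pi i/\tau_1},e^{-2\pi i/\tau_2})\,q,\
z+b\big).
\end{align*}
The quotients form a family whose central fiber $X$ is the product of two
Hopf surfaces and $\Sigma$. Let $p_1,p_2$ be the standard basis of $\C^2$,
and consider the maps
\[
w\mapsto\big(e^{2\pi iw}p_k,\ e^{-2\pi iw/\tau_k}p_k,\ bw\big),\qquad k=1,2.
\]
Translation of $w$ by $1$ corresponds to $g_2$. Translation by $\tau_k$
corresponds to $g_1$, up to an error $b(\tau_k-i)$ in the last coordinate.
For $a=b=0$ we get two disjoint copies of $\C/\Z[i]$ in $X$. Call their union
$Z$.

With $R$ and $J$ as in (\ref{ring}), the same formulas deform $Z$ over $R/J$.
Up to sign, the obstruction to extending it over $R$ is
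$(0,\epsilon\otimes\partial/\partial z)$. Here
$\epsilon\in H^1(\cO_{\C/\Z[i]})$ is the class of the homomorphism
$i\mapsto1$, $1\mapsto0$. It is nonzero, because this homomorphism is not the
restriction of a $\C$-linear map. Contraction with $dz$ maps $T_{Z|X}$ to the
ideal sheaf $I_Z$. It takes the obstruction of the pair $(X,Z)$ to the
coboundary of $\pm(0,\epsilon)$ in $H^2(I_Z)$. This class is nonzero. Indeed
$H^1(X,\C)\to H^1(\cO_X)$ is onto and the two embeddings induce the same map
on fundamental groups, so $H^1(\cO_X)$ maps into the diagonal of
$H^1(\cO_Z)$.

Let $M$ be the blow-up of $X$ along $Z$, with exceptional divisor $E$. The
Fr\"olicher spectral sequence degenerates at $E_1$ for compact curves and
surfaces and their products. Hence it does so for $M$
\cite[Theorem 1.6]{RYY}. Blow up the deformation over $R/J$, and let $\kappa$
represent the obstruction of the resulting deformation of $(M,E)$. Local
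gluing automorphisms preserving $I_Z$ lift uniquely to the blow-up. So the
\v Cech obstruction cocycle of $(M,E)$ is the lift of that of $(X,Z)$. Since
$H^2(\cO_M(-E))=H^2(I_Z)$, we conclude that
\begin{equation}\label{nonzero}
\iota_\kappa dz\neq\db\beta\quad\text{for every }\beta\in A^{0,1}_M
\text{ with }\beta|_E=0 .
\end{equation}

Let $s_E$ define $E$, and put $\varphi=\partial\log|s_E|^2$, $e=\db\varphi$
and $\gamma=\varphi\wedge dz$. The form $\gamma$ is smooth, because $z$ is
locally divisible by an equation of $E$, and $\db\gamma=e\wedge dz$. The form
$\kappa$ also represents an element of $\Obs(M)$. If the conclusion of
Theorem \ref{main} held for constant coefficients on $M$, the proof of
Corollary \ref{products} would give $\beta'\in A^{0,2}_M$ and
$\beta\in A^{0,1}_M$ such that $\db\beta=\iota_\kappa dz$ and
\[
\iota_\kappa\gamma+\beta'\wedge dz+e\wedge\beta
\]
is exact. Pull this back to $E$, to which $\kappa$ is tangent. We have
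$dz|_E=0$, so $\beta|_E$ and $\gamma|_E$ are $\db$-closed. Thus $\gamma|_E$
is a holomorphic $2$-form on a union of $\PP^3$-bundles over curves, and it
vanishes. It follows that $(e\wedge\beta)|_E$ is exact. By the projective
bundle formula, multiplication by $e$ is injective on $H^1(\cO_E)$. So
$\beta|_E$ is exact. Changing $\beta$ by an exact form we get $\beta|_E=0$,
contradicting (\ref{nonzero}).
\end{proof}

\part{Appendices}\label{part3}

\section{Absence of $\lambda$-torsion}\label{torsion}

Here we prove Proposition \ref{free}. By a \emph{bidifferential algebra} we
mean a graded Lie algebra $\cB$ with a finite filtration
$\cB=W^0\supseteq W^1\supseteq\cdots$ satisfying
$[W^i,W^j]\subseteq W^{i+j}$, together with two anticommuting derivations
$d_0,d_1$ of degree one and square zero which preserve $W$. The algebra $\cA$
is one, with $d_0=D''+\delta$ and $d_1=D'$. Call a morphism an
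\emph{equivalence} if it is a $d_0$-quasi-isomorphism on every $W^j$. For a
morphism $\cB\to\cB'$ put
\[
\fc(\cB,\cB')=\prod\nolimits_{k\geq0}\Hom_W\big(S^k(\cB[1]),\cB'[1]\big).
\]
Give $\fc(\cB,\cB')[[\lambda]]$ the Chevalley--Eilenberg differential of
$(\cB,d_0+\lambda d_1)$ with values in $\cB'$. For the identity of $\cA$,
this is the complex in Proposition \ref{free}.

\begin{lemma}\label{invariance}
An equivalence $\cB\to\cB'$ induces $\C[[\lambda]]$-linear quasi-isomorphisms
\[
\fc(\cB,\cB)[[\lambda]]\to\fc(\cB,\cB')[[\lambda]]\leftarrow
\fc(\cB',\cB')[[\lambda]].
\]
\end{lemma}

\begin{proof}
The maps are given by composition. We work over a field and $W$ is finite, so
an equivalence is a filtered homotopy equivalence of $d_0$-complexes. Such
equivalences are preserved on passing to filtered multilinear maps, and
taking invariants under a symmetric group is exact. So for each fixed $k$,
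both maps are quasi-isomorphisms for the differential induced by $d_0$.

Modulo $\lambda$, the remaining part of the differential raises $k$ by one.
The filtration by $k$ is complete, so both mapping cones are acyclic modulo
$\lambda$. Solving order by order in $\lambda$ shows that they are acyclic.
\end{proof}

If $d_1=0$ on $\cB$, then the cohomology of $\fc(\cB,\cB)[[\lambda]]$ is
$H^*(\fc(\cB,\cB))[[\lambda]]$, which has no torsion. So it suffices to join
$\cA$ by equivalences to an algebra with $d_1=0$.

The algebra $\cA$ is the fiber product of
\[
\cB_1=A^*_M(\fp)\longrightarrow\cB_0=A^*_Y(\fp)\longleftarrow
\cB_2=A^*_Y(\fq),
\]
where $\fq$ has the induced filtration. Form the homotopy fiber product
\[
\mathcal P=\big\{(b_1,b_2,z)\in\cB_1\times\cB_2\times(\C[s,ds]\otimes\cB_0):\
z(0)=b_1|_Y,\ z(1)=b_2\big\},
\]
adding the de Rham differential in $s$ to $d_0$. Since $\cB_1\to\cB_0$ is
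onto on each $W^j$, the inclusion $\cA\to\mathcal P$ by constant paths is an
equivalence.

Let $\mathcal Z_i\subseteq\cB_i$ be the kernel of $D'$. Apply (H3) to the
graded components of the bundles $W^j\fp$, $W^j\fp|_Y$ and $W^j\fq$, and
filter by degree in $\fp$ to take care of $\delta$. This shows that
$\mathcal Z_i\to\cB_i$ is an equivalence. Let $\mathcal P'\subseteq\mathcal P$
be the homotopy fiber product of the $\mathcal Z_i$. On each $W^j$, the
projection $\mathcal P\to\cB_1\times\cB_2$ is onto. Its kernel is the tensor
product of $W^j\cB_0$ with the polynomial forms vanishing at $0$ and $1$. The
same holds for $\mathcal P'$, so $\mathcal P'\to\mathcal P$ is an equivalence
by the five lemma. Finally $d_1=0$ on $\mathcal P'$. Lemma \ref{invariance},
applied to $\cA\to\mathcal P\leftarrow\mathcal P'$, proves Proposition
\ref{free}.

\section{Identities for contractions}

In a holomorphic frame one reads off $[\db,\iota_\zeta]=\iota_{\db\zeta}$.
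Contractions kill forms of type $(0,q)$. Hence they commute, in the graded
sense, with one another and with $\overline\theta_\fp$. They also commute
with $\delta$.

For $\xi$ of type $(0,1)$ put $\iota=\iota_\xi$, $L=[\iota,\partial]$ and
$\eta=\iota\theta$. On $A^*_M(\fp)$ we have
\begin{equation}\label{id1}
[\iota,\ad\theta]=\ad\eta,\qquad[\iota,\ad\eta]=0,\qquad
[L,\iota]=\iota_{[\xi,\xi]}.
\end{equation}
The first two hold because $\iota$ is a derivation with $\iota\eta=0$. The
third is Cartan's formula. To check it on scalar forms, write
$\xi=\sum\xi^j\partial_j$ in local coordinates $z^j$. Both sides are
derivations which kill functions and the $d\bar z^j$, and which send $dz^j$
to $2\sum_k\xi^k\wedge\partial_k\xi^j$. For $\fp$-valued forms, a local
connection matrix adds to $L$ a matrix of $(0,1)$-forms, and this commutes
with $\iota$.

Applying $\iota$ once and then twice to $[\theta,\theta]=0$, and using
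$\delta\theta=0$ and the type of $\eta$, we get
\begin{equation}\label{id2}
[\theta,\eta]=[\eta,\eta]=\delta\eta=\iota_\kappa\eta=0 .
\end{equation}
Since $\partial\theta=0$ and $\iota\eta=0$, we have $L\theta=-\partial\eta$
and $L\eta=\iota\partial\eta$. So
$\iota_{[\xi,\xi]}\theta=L\eta-\iota L\theta=2L\eta$. Also
$\db\eta=\iota_{\db\xi}\theta$, because $\db\theta=0$. With
$\kappa=\db\xi-\frac12[\xi,\xi]$, these give
\begin{equation}\label{id3}
\db\eta-L\eta=\iota_\kappa\theta .
\end{equation}

\begin{thebibliography}{DGMS}

\bibitem[BLM]{BLM} R. Bandiera, E. Lepri, M. Manetti, \emph{$L_\infty$
liftings of semiregularity maps via Chern--Simons classes}, Adv. Math. 435
(2023).

\bibitem[Bl]{Bl} S. Bloch, \emph{Semi-regularity and de Rham cohomology},
Invent. Math. 17 (1972).

\bibitem[BF]{BF} R.-O. Buchweitz, H. Flenner, \emph{A semiregularity map for
modules and applications to deformations}, Compositio Math. 137 (2003).

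\bibitem[Ch]{Ch} T. Chen, \emph{The associated map of the nonabelian
Gauss--Manin connection}, Cent. Eur. J. Math. 10 (2012).

\bibitem[Cl]{Cl} H. Clemens, \emph{Cohomology and obstructions I: Geometry of
formal Kuranishi theory}, arXiv:math/9901084; published as \emph{Geometry of
formal Kuranishi theory}, Adv. Math. 198 (2005).

\bibitem[Co]{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics},
J. Differential Geom. 28 (1988).

\bibitem[De]{De} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de
d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[DGMS]{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan,
\emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. 29 (1975).

\bibitem[FM]{FM} D. Fiorenza, M. Manetti, \emph{A period map for generalized
deformations}, J. Noncommut. Geom. 3 (2009).

\bibitem[FS]{FS} Y. Fu, M. Sheng, \emph{Nonabelian Kodaira--Spencer maps},
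arXiv:2509.06050.

\bibitem[GM]{GM} W. Goldman, J. Millson, \emph{The deformation theory of
representations of fundamental groups of compact K\"ahler manifolds}, Publ.
Math. IH\'ES 67 (1988).

\bibitem[HSZ]{HSZ} T. Hu, R. Sun, K. Zuo, \emph{Kodaira--Spencer map on the
Hitchin--Simpson correspondence}, arXiv:2511.14272.

\bibitem[IM]{IM} D. Iacono, M. Manetti, \emph{Semiregularity and obstructions
of complete intersections}, Adv. Math. 235 (2013).

\bibitem[KKP]{KKP} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Hodge
theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).

\bibitem[M1]{M1} M. Manetti, \emph{Cohomological constraint on deformations
of compact K\"ahler manifolds}, Adv. Math. 186 (2004).

\bibitem[M2]{M2} M. Manetti, \emph{Lie Methods in Deformation Theory},
Springer, 2022.

\bibitem[Mar]{Mar} G. Margulis, \emph{Discrete Subgroups of Semisimple Lie
Groups}, Springer, 1991.

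\bibitem[Mo]{Mo} D. Witte Morris, \emph{Introduction to Arithmetic Groups},
Deductive Press, 2015.

\bibitem[NZ]{NZ} Y. Nie, X. Zhang, \emph{A note on semistable Higgs bundles
over compact K\"ahler manifolds}, Ann. Global Anal. Geom. 48 (2015);
arXiv:1506.02146.

\bibitem[Pr]{Pr} J. Pridham, \emph{Semiregularity as a consequence of
Goodwillie's theorem}, Forum Math. Sigma 12 (2024).

\bibitem[Ra]{Ra} Z. Ran, \emph{Universal variations of Hodge structure and
Calabi--Yau--Schottky relations}, Invent. Math. 138 (1999).

\bibitem[RYY]{RYY} S. Rao, S. Yang, X. Yang, \emph{Dolbeault cohomologies of
blowing up complex manifolds}, J. Math. Pures Appl. 130 (2019);
arXiv:1712.06749.

\bibitem[S1]{S1} C. Simpson, \emph{Higgs bundles and local systems}, Publ.
Math. IH\'ES 75 (1992).

\bibitem[S2]{S2} C. Simpson, \emph{The Hodge filtration on nonabelian
cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

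\bibitem[S3]{S3} C. Simpson, \emph{Secondary Kodaira--Spencer classes and
nonabelian Dolbeault cohomology}, arXiv:alg-geom/9712020.

\bibitem[V]{V} R. Vakil, \emph{Murphy's law in algebraic geometry:
badly-behaved deformation spaces}, Invent. Math. 164 (2006).

\bibitem[WX]{WX} X. Wan, W. Xia, \emph{Obstructions of deforming complex
structures and cohomology contractions}, arXiv:2512.02446.

\bibitem[Z]{Z} S. Zucker, \emph{Locally homogeneous variations of Hodge
structure}, Enseign. Math. 27 (1981).

\end{thebibliography}

\end{document}
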